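# No aperiodic class with an oriented centre in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $C^1$-generic diffeomorphism of a closed three-manifold has no aperiodic chain-recurrence class which is partially hyperbolic with an invariantly oriented centre. This is the orientable case, in dimension three, of Bonatti's conjecture that aperiodic classes do not occur far from homoclinic tangencies. Heterodimensional cycles are allowed. The proof extends Crovisier's central models to a whole neighbourhood of the class and makes them piecewise affine.

**Key words:** aperiodic class, central model, partial hyperbolicity, generic dynamics.

**MSC:** 37C20, 37C29, 37D30.

## 0. Introduction

### 0.1 Recurrence without periodic orbits

Conley's theory splits the chain-recurrent set of a diffeomorphism into disjoint compact invariant sets, the chain-recurrence classes. For a $C^1$-generic diffeomorphism, a class which contains a periodic orbit is the homoclinic class of that orbit [BC]. The other classes are called *aperiodic*. Bonatti and Díaz [BD] showed that they are generic in some open sets, in every dimension at least three (see also [BS]). These examples lie in the closure of the homoclinic tangencies, and Bonatti [B] expects that this is unavoidable.

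**Conjecture (Bonatti).** *A $C^1$-generic diffeomorphism far from homoclinic tangencies has no aperiodic class.*

On surfaces this follows from Pujals and Sambarino [PS]. In higher dimension, the known results describe the classes in question or exclude special ones.

- Far from tangencies and from heterodimensional cycles, Crovisier [C2] proved that an aperiodic class is partially hyperbolic, with a one-dimensional neutral centre.
- The partial hyperbolicity holds without any assumption on cycles [CSY].
- Far from tangencies, an aperiodic class cannot be Lyapunov stable [Y]. See [GYZ] for flows, where the general problem is recorded as open.

The attracting part of the dynamics is studied in [CP, CPS], and systems without trapping regions in [CPo]. None of these works excludes aperiodic classes of saddle type.

### 0.2 Main results

Throughout, $M$ is a closed three-manifold. An invariant compact set is *centrally oriented* if it has a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ into three line bundles, and $Df$ preserves a continuous orientation of $E^c$.

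**Main Theorem.** *There is a dense $G_\delta$ subset of $\operatorname{Diff}^1(M)$ whose elements have no centrally oriented aperiodic class.*

With [BC], this settles the question for globally partially hyperbolic systems with an oriented centre.

**Corollary A.** *Consider the partially hyperbolic diffeomorphisms of $M$ which have three one-dimensional bundles and preserve an orientation of the centre. For a $C^1$-generic one, every chain-recurrence class is a homoclinic class.*

This covers, for instance, all small perturbations of time-one maps of Anosov flows on $M$. Far from tangencies, generic aperiodic classes have a one-dimensional centre [CSY] and non-trivial extremal bundles [C2, Propositions 2.7, 4.3, 4.4]. Hence:

**Corollary B.** *For a $C^1$-generic diffeomorphism of $M$ far from homoclinic tangencies, no aperiodic class has an invariant continuous orientation of its centre.*

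We deduce the Main Theorem from a local finiteness statement.

**Addendum.** *Let $C$ be a totally disconnected, centrally oriented class of any $f\in\operatorname{Diff}^1(M)$. There are a neighbourhood $W$ of $C$ and an open set $\mathcal O$, with $f\in\overline{\mathcal O}$, such that each $g\in\mathcal O$ has finitely many classes meeting $W$, and each of them contains a periodic orbit.*

**Remark.** We do not prove the whole conjecture. The non-orientable case and higher dimensions remain open. The orientation is essential in Section 3, and the dimension in Sections 1 and 2.2.

The difficulty is that periodic orbits with a weak central exponent may have tiny invariant manifolds, so that infinitely many of them can be unrelated. The proof has four steps.

- The central models of [C1, C2] have trapping strips on one side of an aperiodic class. This forces the class to be totally disconnected (Section 1).
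- After a perturbation, the central model extends to a neighbourhood of the class and is given by finitely many interval maps (Section 2).
- Where these maps are affine, even weak periodic orbits have central invariant manifolds of uniform size (Section 3).
- The maps can be made piecewise affine, with corners only at harmless places (Section 4).

The monotone perturbation of Section 3 is due to Gan and Shi [GS]. Shi and Wang [SW] used it to connect pseudo-orbits, and Lemma 3.1 adapts their argument. Lemma 3.3 is an analogue of Mañé's ergodic closing lemma [M], and Lemma 3.4 uses Pliss's selection of times. Finiteness results for special skew products with interval fibres appear in [KV, DGR].

### 0.3 Notations and definitions

We write $x\dashv y$ if there are $\varepsilon$-pseudo-orbits from $x$ to $y$ for every $\varepsilon>0$. If $g_n\to g$, any Hausdorff limit of chain-transitive sets of the $g_n$ is chain-transitive for $g$.

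Each class of $f$ has arbitrarily small *filtrating* neighbourhoods $W=U^+\cap U^-$, where the compact set $U^\pm$ is mapped into its interior by $f^{\pm1}$. For $g$ near $f$, we denote by $\Lambda_g$ the maximal invariant set in $W$. It lies in the interior of $W$ and contains every class of $g$ which meets $W$.

For generic $f$, the periodic points are dense in the chain-recurrent set [BC]. We also use the following result.

**Theorem (Bonatti–Díaz–Kiriki [BDK, Theorem 1]).** *Suppose $g$ has a heterodimensional cycle between saddles $p,q$ whose indices differ by one, and one of their homoclinic classes is non-trivial. Then $g$ is $C^1$-approximated by diffeomorphisms with a robust cycle between transitive hyperbolic sets containing the continuations of $p$ and $q$.*

In particular, these continuations lie in one class for an open set of diffeomorphisms accumulating on $g$.

## 1. Aperiodic classes are totally disconnected

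In this section $f$ is $C^1$-generic and $C$ is a centrally oriented aperiodic class. We use an adapted metric [Go].

### 1.1 A trapped side

Each half of $E^c$ carries a central model. By [C2, Proposition 2.2], such a model has arbitrarily thin trapping strips, or has a chain-recurrent central segment, or is repelling. If neither half had thin trapping strips, $C$ would have type (R) or (H). For generic $f$ it would then contain a periodic orbit [C2, Propositions 4.1 and 4.4].

So one half, which we call the upper one, has thin trapping strips. Fix a locally invariant plaque family $\mathcal D^{cs}$ tangent to $E^s\oplus E^c$ over the orbits near $C$. Saturating the strips by strong stable leaves, as in [C2, proof of Proposition 4.4], gives:

**(T)** *Let $r>0$. If the orbit of $x$ stays close enough to $C$, and $y$ is close enough to $x$ in the upper half of $\mathcal D^{cs}_x\setminus W^{ss}_{loc}(x)$, then $d(f^nx,f^ny)<r$ for all $n\ge0$.*

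For nearby points $x,y$, let $(\Delta^s,\Delta^c,\Delta^u)$ be the components of $\exp_x^{-1}y$. Call the pair *unstable* if $3|\Delta^u|>\max(|\Delta^s|,|\Delta^c|)$. Fix $r_0>0$ small. At distances below $r_1=10\|Df\|r_0$, the image of an unstable pair is unstable, and $Df$ transports the sign of $\Delta^u$.

**Lemma 1.1.** *Suppose the orbits of $x,y$ stay close enough to $C$, and $d(x,y)$ is small enough. If $N$ is the first time with $d(f^Nx,f^Ny)\ge r_0$, then the pair $(f^Nx,f^Ny)$ is unstable.*

*Proof.* Otherwise no pair up to time $N$ is unstable. While the stable component dominates, it decreases. So there is a first time $k\le N$ at which the centre component dominates, and the distance at that time is $O(d(x,y))$.

Exchanging $x$ and $y$ if necessary, $f^ky$ lies above $f^kx$. Then $W^{uu}_{loc}(f^ky)$ meets the upper half of $\mathcal D^{cs}_{f^kx}$ at a point $z$ close to $f^kx$. Apply (T) with $r\ll r_0$. The point $f^{N-k}z$ is $r$-close to $f^Nx$, and $f^Ny$ lies on its local strong unstable leaf. Hence the pair at time $N$ is unstable, a contradiction. ∎

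### 1.2 Absence of continua

**Proposition 1.2.** *The class $C$ is totally disconnected.*

*Proof.* Otherwise $C$ contains continua $Q$ of arbitrarily small diameter $d>0$. Use a chart with axes tangent to the splitting at a point of $Q$, and the maximum norm. One coordinate has oscillation $d$ on $Q$. Choose a point of $Q$ where this coordinate takes its middle value, and a periodic point $p$ at distance $\ll d$ from it. The orbit of $p$ can be assumed as close to $C$ as we wish.

*The centre coordinate.* Let $S$ be the surface formed by the lines parallel to the centre axis through $W^{ss}_{loc}(p)$. For $z\in Q$, the leaf $W^{uu}_{loc}(z)$ meets $S$ at a point depending continuously on $z$. At the two extreme points of $Q$, the intersections lie on opposite sides of $W^{ss}_{loc}(p)$. So $W^{uu}(z)$ meets $W^{ss}(p)$ for some $z\in Q$. Symmetrically, $W^{ss}(z')$ meets $W^{uu}(p)$ for some $z'\in Q$. Thus $p\in C$, a contradiction.

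*The unstable coordinate.* Transport an orientation of $E^u$ along the forward orbit of $p$. Let $Q_\pm$ be the set of $z\in Q$ such that some $(f^np,f^nz)$ is an unstable pair of sign $\pm$, the distance having stayed below $r_1$. These sets are open and disjoint, and they contain the two extreme points.

Some $z\in Q$ therefore lies in neither. By Lemma 1.1 its forward orbit stays $r_0$-close to that of $p$. So $\omega(z)$ lies in the centre plaques along the orbit of $p$. Their return map is monotone, hence $\omega(z)\subset C$ contains a periodic orbit, a contradiction.

*The stable coordinate.* Apply the previous case to $f^{-1}$. ∎

## 2. A central model for a neighbourhood

In this section $f$ is arbitrary and $C$ is a totally disconnected, centrally oriented class.

### 2.1 Charts

Choose an adapted metric and $\chi>0$ such that, on $C$,
$$\|Df|_{E^s}\|<e^{-\chi}\min(1,\|Df|_{E^c}\|),\qquad \|Df|_{E^u}\|>e^{\chi}\max(1,\|Df|_{E^c}\|).$$
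Let $g$ be $C^2$ and $C^1$-close to $f$. Cut off the graph transforms outside a neighbourhood of $C$, and apply the Hölder section theorem [HPS]. This gives line fields $E^s_g,E^u_g$ which are invariant on a fixed neighbourhood of $C$ and $\theta$-Hölder, where $\theta\in(0,1)$ depends only on $f$. Fix $\delta>0$ so small that
$$\alpha:=\frac{\chi-\delta}{\chi+\delta}\quad\text{satisfies}\quad \alpha(1+\theta)>1 .$$

The class $C$ has a filtrating neighbourhood $W$ which is a finite disjoint union of arbitrarily small compact sets $W_i$. Around each $W_i$ take coordinates $(x^s,x^c,x^u)$ adapted to the oriented splitting, with the maximum norm. Write $a=x^c$ and $z=(x^s,x^u)$.

We choose the $W_i$ and a $C^1$-neighbourhood $\mathcal U$ of $f$ so small that, for $g\in\mathcal U$, the derivative from chart $i$ to chart $j$ is very close to a constant diagonal matrix. Let $\mu_{ij}\ge e^\chi$ be the modulus of its unstable entry. Suppose $x,y\in W_i$, and $x',y'\in W_j$ are $\rho$-close to $gx,gy$. For $\Delta=y-x$ and $\Delta'=y'-x'$, and a constant $L$, we then have
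$$|\Delta'|\le e^{\delta}\mu_{ij}|\Delta|+L\rho,\qquad
|\Delta^u|=|\Delta|\ge L\rho\ \Longrightarrow\ |\Delta'^u|=|\Delta'|\ge e^{-\delta}\mu_{ij}|\Delta|. \tag{2.1}$$
The symmetric estimates hold for $g^{-1}$.

When $g$ is $C^2$, the plane $E^s_g\oplus E^u_g$ is, in each chart, the kernel of a $\theta$-Hölder form $\omega=da-\beta\cdot dz$, with $|\beta|<1/100$. Invariance gives $g^*\omega=\lambda\omega$, where $\lambda>0$ is $\theta$-Hölder.

### 2.2 Height functions

A *height function* for $g\in\mathcal U$ is a $C^1$ function $h$ near $\Lambda_g$ with the following property. The set $\Lambda_g$ is partitioned into finitely many compact *atoms*, each inside one $W_i$. Near each atom:

- $h-a$ is $1/10$-Lipschitz;
- $h\circ g=F\circ h$, for a $C^1$ interval map $F$ with positive derivative.

**Proposition 2.1.** *The diffeomorphisms with a height function are dense in $\mathcal U$.*

*Proof.* Start from a $C^2$ diffeomorphism $g\in\mathcal U$. Let $\Lambda^\rho$ be the set of points lying on a bi-infinite $\rho$-pseudo-orbit in $W$. Divide it into classes $P$, two points being equivalent if they are joined by steps of length at most $3\rho$ in $\Lambda^\rho$. Below, all constants are independent of $\rho$.

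*Step 1: each $P$ lies in a thin tube.* Let $n\le\infty$ be maximal such that all the pseudo-orbits issued from $P$ visit the same sets $W_i$ up to time $n$. Let $A_n$ be the product of the corresponding $\mu_{ij}$.

If $n$ is finite, two of these pseudo-orbits start $3\rho$-close and are a definite distance apart at time $n$. By (2.1), $e^{\delta n}A_n\ge c/\rho$. Since $A_n\ge e^{\chi n}$, we get
$$e^{-\delta n}A_n\ge (c/\rho)^\alpha .$$
By the second part of (2.1), a difference of points of $P$ whose unstable component dominates has size $O(\rho^\alpha)$. This also holds if $n=\infty$, and the same argument applies to the stable component. So, for some $R=O(\rho^\alpha)$ with $R\ge\rho$,
$$|z(x)-z(y)|\le\max\big(|a(x)-a(y)|,R\big)\qquad (x,y\in P).$$
Interpolate through a maximal subset of $P$ with $R$-separated $a$-coordinates, and smooth. We obtain a *core curve* $\gamma(a)=(\zeta(a),a)$, with $\zeta$ being $1$-Lipschitz, which passes within $O(R)$ of each point of $P$.

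*Step 2: an approximate primitive of $\omega$.* Let $\bar\beta$ be the mollification of $\beta\circ\gamma$ at scale $R$. Then $\bar\beta-\beta\circ\gamma=O(R^\theta)$ and $\bar\beta'=O(R^{\theta-1})$. Put
$$h_P(z,a)=a-\bar\beta(a)\cdot z+\int^a\bar\beta'(s)\cdot\zeta(s)\,ds .$$
On an $O(R)$-tube around the core,
$$dh_P=da-\bar\beta\cdot dz-\bar\beta'\cdot(z-\zeta)\,da=\omega+O(R^\theta).$$
In particular $h_P-a$ is $1/10$-Lipschitz on the tube. The $\rho$-neighbourhoods $N_P$ of the classes $P$ are disjoint. Define $h=h_P$ on $N_P$, and let $N=\bigcup N_P$.

*Step 3: correction of $g$.* Consider a non-empty set $\Omega=N_P\cap g^{-1}(N_{P'})$. For $a$ in an $O(R)$-neighbourhood of $a(\Omega)$, define $F$ by
$$F\circ h_P\circ\gamma=h_{P'}\circ g\circ\gamma .$$
Its domain is a finite union of intervals. Since $d(h_{P'}\circ g)=\lambda\omega+O(R^\theta)$, we have $F'=\lambda+O(R^\theta)$ along the core. Thus $e=h_{P'}\circ g-F\circ h_P$ vanishes on the core and satisfies $de=O(R^\theta)$ near $\Omega$. It follows that $e=O(R^{1+\theta})$ on $\Omega$.

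Take a cutoff $\psi$, supported in $N\cap g^{-1}N$, with $d\psi=O(1/\rho)$. We require $\psi=1$ near the set $\{x\in\Lambda^\rho:\ d(gx,\Lambda^\rho)\le\rho/2\}$. Define $\tilde g(x)$ by moving $g(x)$ along the $a$-axis until its height is $h(gx)-\psi(x)e(x)$. Then
$$d_{C^0}(g,\tilde g)=O(R^{1+\theta})=o(\rho),\qquad d_{C^1}(g,\tilde g)=O\big(R^\theta+R^{1+\theta}/\rho\big)=o(1),$$
because $\alpha(1+\theta)>1$.

Every orbit of $\tilde g$ in $W$ is a $\rho/2$-pseudo-orbit of $g$. Hence $\psi=1$ near $\Lambda_{\tilde g}$, and $h\circ\tilde g=F\circ h$ there. The sets $\Omega$, divided according to the intervals of definition of $F$, give the atoms. ∎

### 2.3 Central systems

**Definition.** A *central system* $F$ consists of a finite directed graph and, for each vertex $v$, a compact interval $I_v$ and a $C^1$ diffeomorphism $F_v$ of $\mathbb R$ with positive derivative. Its *states* are the points of $\mathbb I=\bigsqcup I_v$. A *path* is a sequence of states $a_n\in I_{v_n}$, with edges $v_n\to v_{n+1}$, such that $a_{n+1}=F_{v_n}(a_n)$. We require that bi-infinite paths avoid $\partial\mathbb I$.

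The last condition is open. We give central systems on a fixed $\mathbb I$ the $C^1$ topology.

**Proposition 2.2.** *Let $g$ have a height function. There are a central system $F$ and a continuous map $\tilde F\mapsto g_{\tilde F}\in\mathcal U$, defined near $F$, with $g_F=g$ and the following properties.*

1. *On its maximal invariant set in $W$, $g_{\tilde F}$ is conjugate to the shift on the bi-infinite paths of $\tilde F$.*
2. *Up to a bounded factor, the central derivative along an orbit is the product of the $\tilde F'_{v_n}(a_n)$.*
3. *Points whose paths agree for $n\le0$ lie on one strong unstable leaf. Points whose paths agree for $n\ge0$ lie on one strong stable leaf.*

*Proof.* Fix $m$ large and $\kappa$ small. The *word* of $x\in\Lambda_g$ is the sequence of atoms containing $g^nx$, for $|n|\le m$.

Suppose two points have the same atoms for $|n|<m$, and heights differing by $O(\kappa)$. By (2.1), their difference is exponentially small in $m$ unless its centre component dominates. In that case it is controlled by the heights. So the points are as close as we wish.

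A vertex $v$ is a word together with a component $I_v$ of the closed $\kappa$-neighbourhood of the heights of points with that word. Join two vertices when the second word continues the first. Let $F_v$ be the map of the middle atom, extended from $I_v$ to $\mathbb R$. Every orbit in $\Lambda_g$ gives a path in the interior of $\mathbb I$.

Conversely, given a bi-infinite path, choose $x_n\in\Lambda_g$ with the word of $v_n$ and with height $\kappa$-close to $a_n$. These points form a fine pseudo-orbit. Near $x_n$, the map $g$ sends the surface $\{h=a_n\}$ to $\{h=a_{n+1}\}$. It is hyperbolic on these surfaces, which are almost parallel to the $z$-plane. The shadowing lemma for sequences of hyperbolic maps gives a unique nearby orbit with these heights. It lies in $\Lambda_g$ and has the prescribed words. This proves 1.

The same hyperbolicity gives 3. Item 2 follows from $dh\circ Dg=F'\,dh$, since $dh$ does not vanish on $E^c$.

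The points of $\Lambda_g$ with given vertices form disjoint compact sets. Near each one, use a fixed cutoff and move images along the $a$-axis so that $h\circ g_{\tilde F}=\tilde F_v\circ h$. For $\tilde F$ close to $F$, the maximal invariant set stays where this identity holds. By compactness, each segment of given length in a bi-infinite path of $\tilde F$ is close to a segment of a bi-infinite path of $F$. The same shadowing argument therefore applies. ∎

## 3. Translations of a central system

Let $F$ be a central system, and write $F^t_v=F_v+t$.

An *$\varepsilon$-chain* is defined like a path, except that the jumps $a_{n+1}-F_{v_n}(a_n)$ may have modulus up to $\varepsilon$. Chains define *recurrent* states and their *classes* in the usual way. Classes are compact, avoid $\partial\mathbb I$, and vary upper semicontinuously. An interval of recurrent states lies in a single class. So do the states of any chain-transitive set of $g_F$.

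A set of paths is *hyperbolic* if the products of the $F'_{v_n}(a_n)$ contract uniformly or expand uniformly. A class is hyperbolic if its set of bi-infinite paths is.

A periodic state always comes with its periodic path. If $q$ is contracting, its *basin* $B(q)$ is the open interval of states which converge to $q$ along its periodic word, inside the interior of $\mathbb I$. An expanding $p$ has an *unstable interval* $U(p)$, defined backwards. We identify periodic states with periodic points of $g_F$. Concatenating paths and using Proposition 2.2 gives:

**(S)** *If a path leads from the state of $x\in\Lambda_{g_F}$ to $B(q)$, then $W^{uu}(x)$ meets $W^s(q)$ transversely. If a path leads from $U(p)$ to the state of $x$, then $W^{ss}(x)$ meets $W^u(p)$ transversely.*

### 3.1 Connecting

**Lemma 3.1.** *Let $a,b$ belong to a class $H$, and let $\varepsilon$ be small. For every $\varepsilon$-chain from $a$ to $b$, there are $|t|\le\varepsilon$ and a path of $F^t$ from $a$ to $b$ with the same vertices. If $a$ is a contracting periodic state, it may be replaced by its continuation. The same holds for $b$ if it is expanding.*

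*Proof.* Let $G_t$ be the composition of the $F^t_v$ along the chain. The function $t\mapsto G_t(a)-b$ is increasing, non-positive at $-\varepsilon$ and non-negative at $\varepsilon$. This remains true for the continuations, since contracting periodic states increase with $t$ and expanding ones decrease. So the function vanishes at some $t$.

It remains to show that the resulting sequence stays in $\mathbb I$. Adjust the endpoints of the given chain if continuations are used. We then have two sequences with the same endpoints, whose jumps for $F$ are $e_n$ and $t$, all bounded by $L\varepsilon$ for a constant $L$.

For $s\in[0,1]$, consider the sequence with the same initial point and with jumps
$$(1-s)e_n+st+\tau(s),$$
where $\tau(s)$ is chosen to keep the final point. By monotonicity, $\tau$ is well defined and continuous, $|\tau|\le2L\varepsilon$, and $\tau(0)=\tau(1)=0$.

If the sequence for $s=1$ left the interior of $\mathbb I$, some $s$ would give a $3L\varepsilon$-chain in $\mathbb I$ through $\partial\mathbb I$, with both endpoints $L\varepsilon$-close to $H$. This is impossible for small $\varepsilon$, as $H$ avoids $\partial\mathbb I$. ∎

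Consider the following open properties, where intervals have rational endpoints.

- There is a path from $X$ to $Y$ in the interior of $\mathbb I$. Here $X$ is an open interval or the continuation of a contracting periodic state, $Y$ is an open interval or the continuation of an expanding periodic state, and at least one of them is an interval.
- A given open interval contains an expanding (or contracting) periodic state whose unstable interval (or basin) contains a given compact interval.

Call $F$ *typical* if each of these properties which holds for $F^t$ with arbitrarily small $t$ holds for $F$. Along a family $(F^t)$ there are only countably many such properties. So $F^t$ is typical for a residual set of $t$. Lemma 3.1 now gives:

**Corollary 3.2.** *Let $F$ be typical and $H$ a class. Let $X$ be an open interval meeting $H$, or a contracting periodic state in $H$. Let $Y$ be an open interval meeting $H$, or an expanding periodic state in $H$. If one of them is an interval, there is a path from $X$ to $Y$.*

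### 3.2 Closing

**Lemma 3.3.** *Let $\mu$ be an ergodic measure on the bi-infinite paths, and $\nu$ its marginal on $\mathbb I$. There are $t_k\to0$ and periodic paths of $F^{t_k}$ whose empirical measures on $\mathbb I$ converge to $\nu$.*

*Proof.* Take a recurrent path $(a_n)$ which is generic for $\mu$. If $\nu$ has an atom, we may assume that the path visits it infinitely often. The segments between its first and later visits then suffice.

Assume that $\nu$ has no atom, and fix $\eta>0$. For large $T_0$, the *early* states $a_0,\dots,a_{T_0}$ cut $\mathbb I$ into intervals, among which those longer than $\eta$ have total measure less than $\eta$. Call these intervals *long*. Choose $T_1\gg T_0$ such that, for every $j\ge T_1$, the segment $a_0,\dots,a_j$ has empirical measure close to $\nu$ and spends a proportion at most $2\eta$ in long intervals.

Choose $n>T_1$ with $v_n=v_0$ and $|a_n-a_0|\le\varepsilon$, where $\varepsilon$ is tiny compared with all the previous choices. Lemma 3.1 closes this segment at a parameter $|t_*|\le\varepsilon$. For $t$ between $0$ and $t_*$, let $(a_k^t)$ be the sequence issued from $a_0$ along the same vertices. It lies between $(a_k)$ and $(a_k^{t_*})$, so it is a path.

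Starting from $0$, let $t$ be the first parameter at which two states $a_i^t,a_j^t$ coincide, with $i\le T_0$ and $T_1\le j\le n$. It exists, since $a_0^{t_*}=a_n^{t_*}$. Up to this parameter, no state of index at least $T_1$ has crossed an early state. States of index at most $T_1$ have moved by $o(1)$ as $\varepsilon\to0$. Therefore
$$|a_k^t-a_k|\le\eta+o(1)$$
unless $a_k$ lies in a long interval. The periodic path from time $i$ to time $j$ thus has empirical measure close to $\nu$. ∎

### 3.3 The affine part

We say that $F$ is *affine near* a compact invariant set $K$ of paths if it is affine on a neighbourhood of each state of $K$, and no non-empty product of the corresponding slopes equals $1$.

**Lemma 3.4.** *Let $F$ be typical and affine near $K$. If $K$ is not uniformly contracted, there are a state $y$ of $K$ and an expanding periodic state $p$ in the class of $y$, with $y\in U(p)$. If $K$ is not uniformly expanded, the same holds with a contracting state and its basin.*

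*Proof.* We prove the first assertion; the second is symmetric. Let $F$ be affine on the $c$-neighbourhood of each state of $K$, and put $S_n=\sum_{k<n}\log F'_{v_k}(a_k)$.

We claim that there is $c'>0$ such that, for every $\varepsilon>0$, some $F^t$ with $|t|\le\varepsilon$ has an expanding periodic state which is $2\varepsilon$-close to a state of $K$, and whose unstable interval has radius at least $c'$.

*Case 1: the sums $S_n$ are not bounded above on $K$.* Some segments have arbitrarily many record times, at which $S_n$ exceeds all its earlier values. We can select them with values differing by at least $1$. Two of them, $i<j$, have the same vertex and $|a_i-a_j|\le\varepsilon$.

Since $j$ is a record time, the inverse branch along the segment from $i$ to $j$ is defined and affine on $[a_j-c,a_j+c]$. It contracts by at least $e^{-1}$ and sends $a_j$ to $a_i$. Its fixed point is as required, with $t=0$.

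*Case 2: $S_n\le L$ on $K$.* As $K$ is not uniformly contracted, some path has $0\le S_n\le L$ for all $n\ge0$. The orbit of this path in the extension which also records $S_n$ is relatively compact. Its closure contains a recurrent point, which we now use.

Take a close return $j>0$. We have $S_j\ne S_0$ by the assumption on the slopes. If $S_j<S_0$, a later and much closer return $k$ has $S_k>S_j$. In both cases we obtain times $i<j$ with
$$v_i=v_j,\qquad |a_i-a_j|\le\varepsilon,\qquad S_j>S_i,$$
and all partial products of slopes lie in $[e^{-L},e^L]$.

Choose $t$ by the equation
$$t\sum_{i<l\le j}e^{S_j-S_l}=a_i-a_j .$$
Then $|t|\le\varepsilon$. The $F^t$-path from $a_i$ deviates from the original one by at most $e^L\varepsilon$, so it remains in the affine region and closes. It is expanding, and its unstable interval has radius at least $ce^{-L}/2$. This proves the claim.

Let $y$ be an accumulation point of these periodic states. Since $F$ is typical, $F$ itself has expanding periodic states $p_n\to y$ whose unstable intervals contain a fixed neighbourhood of $y$. For large $m,n$ we have $p_m\in U(p_n)$. So these states lie in one class, and this class contains $y$. ∎

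## 4. Making the central system affine

A piecewise affine approximation has corners, near which Lemma 3.4 does not apply. We place each corner either outside the recurrent set or on a path from an expanding periodic state to a contracting one in the same class.

### 4.1 Corners outside the recurrent set

A finite union $A\subset\mathbb I$ of compact intervals is *trapping* if, for each edge $v\to v'$, the set $F_v(A\cap I_v)$ misses the closure of $I_{v'}\setminus A$. This is a $C^0$-open condition. A neighbourhood of $\partial A$ is non-recurrent for all $C^0$-close systems.

Every non-recurrent state $b$ is accumulated by boundary points of trapping sets. Indeed, for small $\varepsilon$ no $\varepsilon$-chain returns from the $\varepsilon$-neighbourhood of $b$ to itself. Take the closure of the union of $[b-\varepsilon/2,b+\varepsilon/2]$ with the endpoints of all $\varepsilon$-chains issued from it.

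Replacing $F$ by its affine interpolation between two points preserves a trapping set $A$, provided that no point of $\partial A$ lies strictly between them. This is because the images of $A$ do not change.

**Proposition 4.1.** *Every central system is $C^1$-approximated by a system $F$ with finitely many disjoint compact intervals, called cells, such that:*

1. *every state of every cell is recurrent, for all systems $C^1$-close to $F$;*
2. *$F$ is locally affine outside $Z\cup Z'$, where $Z,Z'$ are finite unions of compact intervals, $Z$ lies in the interiors of the cells, and $Z'$ is non-recurrent.*

*Proof.* Fix $\eta>0$. First approximate the system by one which is affine outside a compact subset of the interiors of finitely many cells. We arrange that the derivative oscillates by less than $\eta$ on each cell. We also arrange that the cells are shorter than $\eta$ times their mutual distances.

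We now discard cells by induction. At each stage we have a finite set $E$, formed by $\partial\mathbb I$ and the boundaries of some trapping sets. The remaining cells avoid $E$. The components of the complement of $E$ and of the remaining cells are called *pieces*. The system is affine on each piece and slightly beyond its ends inside the cells. It is $C^1$, except for corners at $E$. Initially $E=\partial\mathbb I$.

Suppose that arbitrarily small $C^1$ perturbations create a non-recurrent state in a remaining cell. Choose such a perturbation, small enough to preserve the previous trapping sets, and proceed as follows.

- Add to $E$ the boundary of a trapping set which has a boundary point in that cell.
- Discard all the cells which meet $E$.
- Interpolate affinely on every piece.
- Smooth the corners at the ends of the remaining cells, in thin collars inside them.

All the trapping sets persist. The procedure stops after finitely many steps, and the remaining cells then satisfy 1.

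We check that the total change of derivative is $O(\eta)$. Up to arbitrarily small errors, the slope of a piece changes only when the piece absorbs part of a discarded cell. The new slope is an average of the previous derivatives. If this piece touches a remaining cell, it contains the whole interval between two consecutive original cells, so its slope changes by $O(\eta)$. This happens at most once on each side of a remaining cell.

Consequently, on each remaining cell and its two adjacent pieces, the derivative stays within $O(\eta)$ of its initial values. Discarding that cell then changes the derivative there by $O(\eta)$. Each point is affected by the discarding of at most two cells. This proves the estimate.

Finally, smooth the corners in a small neighbourhood $Z'$ of $E$. This neighbourhood is robustly non-recurrent, so property 1 is unaffected. ∎

With the cells fixed, properties 1 and 2 persist under small translations and small perturbations supported in the interiors of the cells. They also persist under small changes of the finitely many slopes, if we enlarge $Z$ and $Z'$ slightly. We can therefore make the logarithms of the slopes rationally independent, and then make $F$ typical.

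### 4.2 Corners inside a class

**Lemma 4.2.** *In Proposition 4.1 we may also require the following for each cell $J$. Either the class of $J$ is hyperbolic, or there are an expanding periodic state $p_J$ and a contracting one $q_J$ whose continuations belong to the class of $J$ for all nearby systems.*

*Proof.* Both alternatives are open, so we treat the cells one at a time. Suppose that the first cannot be reached by a small perturbation preserving 1 and 2. We construct $p_J$; the construction of $q_J$ is then symmetric.

Take $F$ typical, with independent slopes. The class $H$ of $J$ is not uniformly contracted. So its paths carry an ergodic measure $\mu$ whose marginal $\nu$ satisfies $\int\log F'\,d\nu\ge0$.

Suppose first that $\operatorname{supp}\nu$ avoids $Z$. Lemma 3.4 gives an expanding periodic state $p\in H$. By Corollary 3.2, there is a path from $\operatorname{int}J$ to $p$, and a path from $U(p)$ to $\operatorname{int}J$. Both persist under perturbation. By property 1, $p$ remains in the class of $J$.

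Otherwise $\nu(\operatorname{int}J')>0$ for some cell $J'\subset H$. Corollary 3.2 gives paths in both directions between the interiors of $J$ and $J'$. These cells therefore remain in one class for all nearby systems.

By Lemma 3.3, arbitrarily small translations have periodic paths with exponent at least $-o(1)$, which spend a fixed positive proportion of time in $\operatorname{int}J'$. Multiply the derivative by $e^\eta$ at their finitely many states in $\operatorname{int}J'$, without changing the values. This is a perturbation of size $O(\eta)$, supported in $\operatorname{int}J'$. For a small enough translation, the periodic path becomes expanding. It passes through $\operatorname{int}J'$, so it belongs robustly to the class of $J$. ∎

**Proposition 4.3.** *Every central system is $C^1$-approximated by a typical system with the following property. Let $K$ be a non-hyperbolic compact invariant set of paths, with all its states in one class $H$. Then $H$ contains an expanding periodic state $p$ and a contracting one $q$ such that:*

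- *a path leads from $U(p)$ to a state of $K$;*
- *a path leads from a state of $K$ to $B(q)$.*

*Paths of length zero are allowed.*

*Proof.* Start from a typical system satisfying Lemma 4.2. For each cell $J$ with non-hyperbolic class, fix open intervals $U_J\ni p_J$ and $B_J\ni q_J$, relatively compact in $U(p_J)$ and $B(q_J)$. They remain in the unstable interval and the basin under small $C^1$ perturbations.

Call a state *protected* if it lies on a path from some $U_J$ to the corresponding $B_J$. Two applications of Corollary 3.2 show that protected states are dense in each of these cells.

Choose an $\eta$-dense finite set of protected states in the interior of each such cell $J$, with points on both sides of $Z\cap J$. For each of them choose a protecting path. Let $E$ be the finite set of all states on these paths. In each such cell, replace $F$ by its affine interpolation between consecutive points of $E$.

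The values at $E$ are unchanged, so every state of $E$ is still protected. Hence a neighbourhood of $E$ is protected for all $C^0$-close systems. Smooth the new corners inside a smaller closed neighbourhood $Z''$ of $E$. Then make the slopes independent and the system typical, by much smaller perturbations.

The total perturbation is $C^1$-small when $\eta$ is small, so the alternatives of Lemma 4.2 persist. The resulting system is locally affine outside three sets: the non-recurrent set $Z'$, the cells with hyperbolic class, and the protected set $Z''$.

The states of $K$ avoid the first two. If one lies in $Z''$, the corresponding $p_J,q_J$ are as required. Otherwise $F$ is affine near $K$, and both assertions of Lemma 3.4 apply. ∎

## 5. Proofs of the main results

**Proof of the Addendum.** Take $W$ and $\mathcal U$ as in Section 2. By Propositions 2.1, 2.2 and 4.3, the map $f$ is approximated by diffeomorphisms $g=g_F$, where $F$ satisfies Proposition 4.3. It suffices to find the required open set arbitrarily close to such a $g$.

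*A finite covering.* Let $K\subset\Lambda_g$ be chain-transitive.

Suppose that $K$ is hyperbolic. By shadowing and the uniform size of local invariant manifolds, there is a periodic orbit near $K$ with the following property. For $g'$ close to $g$, every class of $g'$ which is Hausdorff-close to $K$ contains the continuation of that orbit.

Suppose that $K$ is not hyperbolic. Proposition 4.3 and (S) give saddles $p,q$ in one class of $F$, and points $x,x'\in K$, such that $W^{uu}(x)$ meets $W^s(q)$ and $W^{ss}(x')$ meets $W^u(p)$ transversely. These intersections persist. For $g'$ close to $g$, every class $C'$ of $g'$ which is Hausdorff-close to $K$ therefore satisfies
$$p_{g'}\dashv C'\dashv q_{g'} . \tag{5.1}$$

The chain-transitive subsets of $\Lambda_g$ form a compact set for the Hausdorff topology. Every class of a nearby $g'$ in $W$ is close to one of them. We obtain finitely many periodic orbits and finitely many pairs $(p,q)$ such that, for all $g'$ near $g$, each class in $W$ contains one of these orbits or satisfies (5.1) for one of these pairs.

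It remains to make $q_{g'}\dashv p_{g'}$ hold for all the pairs, on an open set.

*One class of $F$.* Let $H$ be a class of $F$ containing one of the pairs. By Corollary 3.2 and (S), all contracting periodic states in $H$ are homoclinically related for $g$. So are all expanding ones. These relations are open, so it is enough to treat one pair $(p,q)$ in $H$.

Corollary 3.2 gives a path from $U(p)$ to $B(q)$. Its initial state can vary in an open interval $X\subset H$ disjoint from the periodic path of $q$. The same corollary gives a path from $q$ to $X$. Hence $q$ has a transverse homoclinic orbit, and $W^u(p)$ meets $W^s(q)$ transversely.

By Lemma 3.1, there are arbitrarily small $t$ for which $F^t$ has a path from the continuation of $q$ to that of $p$. Then $g_{F^t}$ has a heterodimensional cycle between these saddles, and the homoclinic class of $q$ is non-trivial. By [BDK], there are diffeomorphisms $g_H$ arbitrarily close to $g$ for which $p$ and $q$ lie robustly in one class. Passing to the limit, $p$ and $q$ also lie in one class $C_H$ of $g$.

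*All the classes.* Distinct classes $H$ give distinct classes $C_H$. Choose filtrating neighbourhoods of these finitely many classes, with disjoint slightly larger neighbourhoods. Using fixed cutoffs, construct $g'$ equal to $g_H$ near the neighbourhood of $C_H$, for each $H$, and equal to $g$ away from them. It is arbitrarily close to $g$.

Fine pseudo-orbits between $p$ and $q$ stay in the corresponding filtrating neighbourhood. So all the required relations hold for every diffeomorphism near $g'$. By (5.1), each class of such a diffeomorphism in $W$ contains one of finitely many periodic orbits. ∎

**Proof of the Main Theorem.** Let $V$ range over a countable basis of open sets of $M$. Let $\mathcal T(V)$ be the interior of the set of diffeomorphisms for which every class meeting $V$ contains a periodic orbit. For generic $f$ and every $V$, if $f\in\overline{\mathcal T(V)}$ then $f\in\mathcal T(V)$.

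Suppose that such an $f$, also satisfying the generic assumptions of Section 1, has a centrally oriented aperiodic class $C$. By Proposition 1.2, $C$ is totally disconnected. Take $W$ from the Addendum, and a basic open set $V\subset W$ which meets $C$. The Addendum gives $f\in\overline{\mathcal T(V)}$, hence $f\in\mathcal T(V)$. So $C$ contains a periodic orbit, a contradiction. ∎
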